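\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[left=3cm,right=3cm,bottom=3.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[Scalar curvature and the energy identity in codimension two]{Concentration of scalar curvature and\\ the energy identity in codimension two}
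\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scalar curvature measures $R_j\,\dvol_j$ of a noncollapsing sequence of $n$-manifolds with Ricci curvature bounded below. Naber's energy identity conjecture predicts that they converge, with $(n-2)$-dimensional density $4\pi(1-\Theta)$ on the singular set $\cS$ of the limit space, where $\Theta$ is the volume density. We show that, for every $n\ge3$, this prediction is true as an inequality and false as an identity. More precisely, by slicing and the Gauss--Bonnet theorem we prove that every limit measure $\mu$ satisfies the sharp bound
$$\mu\mres\cS\ge4\pi(1-\Theta)\,\cH^{n-2}\mres\cS,$$
and we show that along a rotationally symmetric edge every density between $4\pi(1-\Theta)$ and $2\pi(\Theta^{-1}-\Theta)$ occurs. In particular, the measures need not converge. As an application, we construct metrics on $\R^3$ with positive Ricci curvature and asymptotic volume ratio $V>0$ for which the Cohn-Vossen type formula $r^{-1}\int_{B_r}R\to8\pi(1-V)$ fails.
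\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a sequence of solutions to a geometric equation degenerates, part of its energy collects along a set of lower dimension, and one would like to compute that part from the singularities which form there. Such \emph{energy identities} are classical in the critical dimension. Above it they are much harder, a notable success being the theorem of Naber--Valtorta for Yang--Mills connections \cite{NV}. The oldest example belongs to Riemannian geometry: when the tip of the flat cone
$$C_\alpha:=(\R^2,\ d\rho^2+\alpha^2\rho^2d\theta^2),\qquad0<\alpha<1,$$
is rounded off, the Gauss--Bonnet theorem forces the scalar curvature $R$ to have integral $4\pi(1-\alpha)$, however the rounding is done.

The natural setting for this example in higher dimensions is the theory of Cheeger and Colding \cite{CC96,CC97}. Consider complete $n$-manifolds converging in the pointed Gromov--Hausdorff sense,
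\begin{equation}\label{setting}
(M_j,g_j,p_j)\to(X,d,p),\qquad\Ric_{g_j}\ge-\lambda g_j,\qquad\inf_j\vol(B_1(p_j))>0,
\end{equation}
where $\lambda\ge0$. Let $\Theta(x):=\lim_{r\to0}\cH^n(B_r(x))/(\omega_nr^n)$ be the volume density and $\cS:=\{\Theta<1\}$ the singular set. Outside a set of dimension at most $n-3$, each $x\in\cS$ has $\R^{n-2}\times C_{\Theta(x)}$ as a tangent cone \cite{CC97}, and $\cS$ is $(n-2)$-rectifiable \cite{CJN}. Naber's \emph{energy identity conjecture} \cite[Conjecture 2.20]{Naber} predicts a positive answer to the following question.

\begin{question}\label{q.naber}
In the setting \eqref{setting}, do the measures $R_{g_j}\dvol_{g_j}$ converge? Is the restriction of the limit to $\cS$ equal to $4\pi(1-\Theta)\cH^{n-2}\mres\cS$?
\end{question}

(The constant is written as $2\pi$ in \cite{Naber}, where the model case is computed with the Gauss curvature.) Under a lower bound on the \emph{sectional} curvature both answers are positive, by the work of Lebedeva--Petrunin \cite{LP}. The conjecture also proposes a form for the limit on the regular set. N.~Li \cite{Li} has pointed out that fractal terms must be allowed there, already for convex surfaces, but this does not affect Question \ref{q.naber}. Under a lower Ricci bound, Jiang--Liu \cite{JL} have shown that the measures are locally bounded when the $M_j$ are K\"ahler, while Hao--Zhu \cite{HZ} and Xu \cite{XuCollapse} have shown that the scalar curvature integral can be arbitrarily large when collapsing is allowed.

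Here we answer Question \ref{q.naber} for all $n\ge3$: \emph{the conjectured density is the least one that can occur, and a whole interval of larger ones occurs as well}. The angle defect is thus related to scalar curvature in the way a $\Gamma$-limit is related to a sequence of energies. Our approach comes from one such result, the convergence of the $\mathrm{SU}(2)$-Yang--Mills--Higgs energies to the codimension-three area, due to Parise--Pigati--Stern \cite{PPS}.

\subsection{The sharp lower bound and the failure of equality}\hfill\\
We regard the spaces in \eqref{setting} as embedded in a common proper metric space, on which test functions are defined. The first theorem is the $\liminf$ inequality. It requires no upper bound on the curvature.

\begin{theorem}\label{thm.liminf}
In the setting \eqref{setting} with $n\ge3$, every continuous, compactly supported $\varphi\ge0$ satisfies
$$\liminf_{j\to\infty}\int_{M_j}\varphi\,(R_{g_j}+n\lambda)\,\dvol_{g_j}\ge4\pi\int_{\cS}\varphi\,(1-\Theta)\,d\cH^{n-2}.$$
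In particular, any subsequential limit $\mu$ of $R_{g_j}\dvol_{g_j}$ has $\mu\mres\cS\ge4\pi(1-\Theta)\cH^{n-2}\mres\cS$.
\end{theorem}

This half of the identity is enough for the application proposed in \cite{Naber}. Whenever $\int_{B_2(p_j)}R_{g_j}$ stays bounded, as it does in the K\"ahler case, we get $\int_{\cS\cap B_1(p)}(1-\Theta)\,d\cH^{n-2}\le C$, and hence $\cH^{n-2}(\{\Theta\le1-\epsilon\}\cap B_1(p))\le C/\epsilon$.

For the converse, let $X$ be a smooth $n$-manifold and $Z\subset X$ a properly embedded submanifold of codimension two. We say that a smooth metric $g$ on $X\setminus Z$ has an \emph{edge of angle $2\pi\alpha$} along $Z$ if a neighborhood of $Z$ is identified with a neighborhood of $Z\times\{0\}$ in $Z\times\R^2$ on which
\begin{equation}\label{edge}
g=d\rho^2+g_\rho+\alpha^2F(z,\rho)^2d\theta^2.
\end{equation}
Here $0<\alpha<1$, the $g_\rho$ are metrics in the $Z$ directions, and $d\rho^2+g_\rho+F^2d\theta^2$ is required to be smooth across $Z$. Then $\cS=Z$ and $\Theta=\alpha$ on $Z$.

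\begin{theorem}\label{thm.recovery}
Let $n\ge3$, and let $(X,g)$ be complete, with an edge of angle $2\pi\alpha$ along a compact $Z$ and with $\Ric_g\ge\lambda_0g$ on $X\setminus Z$ for some $\lambda_0\in\R$. For every Borel function
$$e:Z\to[\,4\pi(1-\alpha),\ 2\pi(\alpha^{-1}-\alpha)\,]$$
there are smooth metrics $g_j$ on $X$, with $g\le g_j\le\alpha^{-2}g$ and $\Ric_{g_j}\ge(\lambda_0-\frac1j)g_j$, which converge to $g$ in the pointed Gromov--Hausdorff sense and satisfy
$$R_{g_j}\dvol_{g_j}\rightharpoonup^*R_g\,\dvol_g+e\,\cH^{n-2}\mres Z.$$
\end{theorem}

The left endpoint shows that Theorem \ref{thm.liminf} is sharp. The right endpoint is larger by the factor $\frac{1+\alpha}{2\alpha}$, so the conjecture fails at every cone angle.

\begin{corollary}\label{cor.false}
Both parts of Question \ref{q.naber} have a negative answer for every $n\ge3$. In fact, there is a noncollapsing, Gromov--Hausdorff convergent sequence of metrics on $S^n$ with $\Ric\ge n-1$ whose total scalar curvatures are bounded and do not converge.
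\end{corollary}

\begin{proof}
Take $g=d\rho^2+\cos^2\!\rho\,g_{S^{n-2}}+\alpha^2\sin^2\!\rho\,d\theta^2$, with $0\le\rho\le\pi/2$. Apply Theorem \ref{thm.recovery} with two different constants $e$, interlace the two sequences, and rescale by factors tending to $1$.
\end{proof}

We now explain the role of \cite{PPS}. There, the pairing of the curvature with a Higgs field $\Phi$ is identified with $|\Phi|$ times the Euler form of the plane bundle $\Phi^\perp$, up to an error quadratic in $\nabla\Phi$. After slicing, the quantization of this Euler form determines the limit. We apply the same idea to the Levi-Civita connection and the field
$$\Phi=dv^1\wedge\dots\wedge dv^{n-2},$$
where $v$ is a harmonic splitting map. The bundle $\Phi^\perp$ is then tangent to the level surfaces of $v$, and $|\Phi|$ is the Jacobian in the coarea formula. What is quantized is therefore the \emph{weighted} curvature $|\Phi|R$. In \cite{PPS} the weight is removed by assuming that $|\Phi|\to1$ fast enough. In our setting the maximum principle gives $|\Phi|\le1+o(1)$, which leads to Theorem \ref{thm.liminf}. But a lower Ricci bound does not force $|\Phi|\to1$ where the curvature lives, and this leads to Theorem \ref{thm.recovery}.

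The Gauss--Bonnet theorem was applied to level sets of splitting maps by Cheeger--Colding--Tian \cite{CCT}, under an integral smallness assumption on the full curvature tensor. In dimension three, Stern \cite{Stern} combined it with the Bochner formula to study scalar curvature. Our main difficulty is that $dv$ may degenerate, while the error terms involve the Hessian of $v$ divided by the singular values of $dv$. Proposition \ref{prop.energy} controls these terms, sharpening the slicing theorem of Cheeger--Naber \cite{CN}. We must also show that the slices have no genus outside a small family of balls. For slices missing those balls, related topological results were obtained by Bru\`e--Pigati--Semola \cite{BPS}.

In the metrics of Theorem \ref{thm.recovery}, the cone angle opens up over a very large number of scales while the edge is stretched. The closest construction we know is the Ricci-positive toric cap of Hao--Zhu \cite[Section 2]{HZ}, where this mechanism already appears, in dimension three and with the angle tending to zero. We carry it out at a fixed angle, inside an arbitrarily thin tube, and compute the resulting density.

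\subsection{Scalar curvature at infinity and further questions}\hfill\\
Let $M^3$ be complete, with $\Ric\ge0$ and $V:=\lim_{r\to\infty}\vol(B_r(p))/(\omega_3r^3)>0$. The formula
\begin{equation}\label{cv}
\lim_{r\to\infty}\frac1r\int_{B_r(p)}R=8\pi(1-V)
\end{equation}
was proved by Xu \cite{XuPole} when $M$ has a pole, and by Hu \cite{Hu} when the sectional curvature is nonnegative. Without these assumptions, Chen--Xu--Zhang proved a version in which $R$ carries a weight built from the Green's function; see \cite[Theorem 1.5 and Conjecture 1.7]{CXZ}. The example of \cite{HZ} has $V=0$. We show that the weight cannot be dropped for any $V\in(0,1)$.

\begin{theorem}\label{thm.infinity}
Let $0<V<1$ and $8\pi(1-V)<L<4\pi(V^{-1}-V)$. There is a complete metric on $\R^3$, with $\Ric>0$ and asymptotic volume ratio $V$, for which the limit in \eqref{cv} equals $L$. There is also one for which the limit does not exist.
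\end{theorem}

We do not prove an upper bound for the density, and we do not identify the limit on the regular set. The examples suggest the following replacement for Question \ref{q.naber}.

\begin{question}
Does every limit $\mu$ in the setting \eqref{setting} satisfy $\mu\mres\cS\le2\pi(\Theta^{-1}-\Theta)\cH^{n-2}\mres\cS$? Is $\mu\mres(X\setminus\cS)$ determined by $X$?
\end{question}

\section{Preliminaries and two pointwise formulas}\label{sec.prelim}

Throughout, $k:=n-2$, and symmetric matrices are ordered as quadratic forms. From \cite{CC96,CC97} we freely use volume convergence, the correspondence between splitting maps and Euclidean factors of limit spaces, and cutoff functions at scale $r$ with $r|\nabla\varphi|+r^2|\Delta\varphi|\le C$.

\subsection{Splitting maps}\hfill\\
For a harmonic map $v=(v^1,\dots,v^m)$ we write
$$G:=(\langle\nabla v^a,\nabla v^b\rangle)_{a,b},\qquad\bar G(x,r):=\fint_{B_r(x)}G,\qquad\omega^\ell:=dv^1\wedge\dots\wedge dv^\ell,$$
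and $J:=|\omega^m|=\sqrt{\det G}$. Where $J>0$, the norm of the \emph{normalized Hessian} is defined by
$$|H_v|^2:=\sum_{a,b}(G^{-1})_{ab}\langle\nabla^2v^a,\nabla^2v^b\rangle.$$
It is unchanged if $v$ is replaced by $Tv$ with $T\in\mathrm{GL}(m)$, and
\begin{equation}\label{JH}
J|H_v|\le C|\nabla v|^{m-1}|\nabla^2v|.
\end{equation}
The map $v$ is \emph{$\epsilon$-splitting} on $B_r(x)$ if, on this ball,
$$|\nabla v^a|\le1+\epsilon,\qquad\fint|G-I|^2\le\epsilon^2,\qquad r^2\fint|\nabla^2v|^2\le\epsilon^2.$$
We say that $v$ is \emph{$\epsilon$-split} on $B_r(x)$ if $Tv$ is $\epsilon$-splitting there for some lower triangular $T$ with positive diagonal. In that case
\begin{equation}\label{doubling}
(1-C\epsilon)\bar G(x,r)\le\bar G(x,r/2)\le(1+C\epsilon)\bar G(x,r).
\end{equation}
The \emph{singular scale} $s^\delta_x$ is the infimum of those $s>0$ such that
\begin{equation}\label{sing.scale}
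r^2\,\big|\Delta|\omega^\ell|\big|(B_r(x))\le\delta\int_{B_r(x)}|\omega^\ell|\qquad\text{for all }s\le r<\tfrac12\text{ and }1\le\ell\le m.
\end{equation}
We need the higher order estimate and the transformation theorem of Cheeger--Naber.

\begin{theorem}[{\cite[Section 1]{CN}}]\label{thm.CN}
For each $\epsilon>0$ there is $\delta(n,\epsilon)>0$ such that, if $\Ric\ge-\delta$ and $v:B_2(p)\to\R^m$ is $\delta$-splitting, then:
\begin{enumerate}
\item each $\Delta|\omega^\ell|$ is a measure, with $|\Delta|\omega^\ell||(B_{3/2}(p))\le\epsilon\vol(B_{3/2}(p))$;
\item $v$ is $\epsilon$-split on $B_r(x)$ whenever $x\in B_1(p)$ and $s_x^\delta\le r\le\frac12$, $r>0$.
\end{enumerate}
\end{theorem}

On almost Euclidean balls we use the harmonic charts of Cheeger--Jiang--Naber.

\begin{theorem}[{\cite[Section 7]{CJN}}]\label{thm.chart}
For each small $\epsilon>0$ there is $\delta(n,\epsilon)>0$ with the following property. Suppose that $\Ric\ge-\delta$, that $\vol(B_{100}(x))\ge(1-\delta)\omega_n100^n$, and that $v$ is $\delta$-splitting on $B_{100}(x)$ with $v(x)=0$. Then $v$ consists of the first components of an $\epsilon$-splitting map $u:B_{10}(x)\to\R^n$, with $u(x)=0$, such that:
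\begin{enumerate}
\item $u$, and hence $v$, is $\epsilon$-split on $B_r(y)$ for all $y\in B_5(x)$ and $0<r\le1$;
\item $u$ maps $B_5(x)$ diffeomorphically onto a set containing $B_4(0)$, and for points of $B_5(x)$ at distance $d$ we have $\frac12\min\{d,d^2\}\le|u(y)-u(y')|\le(1+\epsilon)d$;
\item $\int_{B_5(x)}|H_u|\le C(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ball is close to a Euclidean ball and $v$ is close to an orthogonal projection, so $v$ can be completed to a splitting map with $n$ components. Items (1) and (2) are then the geometric transformation theorem and the canonical Reifenberg theorem of \cite{CJN}.

For (3), let $G$ be the Gram matrix of $u$, and let $\mathcal M\in L^2$ be the maximal function of $|\nabla^2u|$ over radii at most $1$. By (1) and \eqref{doubling}, $\bar G(y,r)\ge c\,r^{1/2}I$. The Poincar\'e inequality and a telescoping sum give $|G(y)-\bar G(y,r)|\le Cr\mathcal M(y)$. Taking $r$ to be a small multiple of $(1+\mathcal M(y))^{-2}$, we get $G\ge c(1+\mathcal M)^{-1}I$. Hence $|H_u|\le C(1+\mathcal M)^{3/2}$.
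\end{proof}

We write $P_t$ for the heat semigroup and $p_t$ for its kernel. If $\Ric\ge-1$ and $0<t\le2$, the estimates of Li--Yau \cite{LY} give, with $C=C(n)$ and $d=d(x,y)$,
\begin{equation}\label{heat}
C^{-1}e^{-d^2/3t}\le\vol(B_{\sqrt t}(x))\,p_t(x,y)\le Ce^{-d^2/5t},\qquad|\nabla_xp_t(x,y)|\le Ct^{-1/2}p_{2t}(x,y).
\end{equation}

\subsection{The Higgs field of a harmonic map}\hfill\\
Now let $v$ be harmonic with $k$ components, and set $\Phi:=\omega^k$ and $H:=H_v$, so that $J=|\Phi|$. On $\{J>0\}$ let $N:=\ker dv$ be the plane bundle orthogonal to $\Phi$. Let $\Pi$ be the orthogonal projection onto $N$, and $K$ the Gauss curvature of the slices $\Sigma_z:=v^{-1}(z)$. Normalizing $G=I$ at a point shows that
\begin{equation}\label{gradP}
|\nabla\Pi|+|\nabla\log J|\le C|H|.
\end{equation}
In particular the second fundamental form of the slices is $O(|H|)$. The next lemma is our counterpart of the Euler form identity in \cite[Section 2]{PPS}.

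\begin{lemma}\label{lem.euler}
On $\{J>0\}$ there is a smooth vector field $W$ with $|W|\le C|H|$ and
$$J\tr_N\Ric=2JK+\dive(JW)+O(J|H|^2).$$
\end{lemma}

\begin{proof}
Take local orthonormal frames $e_1,e_2$ of $N$ and $e_3,\dots,e_n$ of $N^\perp$, and set
$$K_{mix}:=\sum_{i\le2<a}\sec(e_i,e_a),\qquad W:=\sum_{i\le2}(I-\Pi)\nabla_{e_i}e_i+\sum_{a>2}\Pi\nabla_{e_a}e_a.$$
Then $\tr_N\Ric=2\sec(N)+K_{mix}$, and the Gauss equation gives $\sec(N)=K+O(|\nabla\Pi|^2)$. Walczak's formula \cite{Walczak} for a pair of complementary orthogonal distributions says that $\dive W-K_{mix}$ is a universal quadratic expression in $\nabla\Pi$. Multiply by $J$ and use \eqref{gradP}.
\end{proof}

For a positive definite matrix $A$ and a symmetric matrix $U$, write $\|U\|_A:=|A^{-1/2}UA^{-1/2}|$. Set
$$Q:=|\tr(G^{-1}\nabla G)|^2-\|\nabla G\|_G^2=4|\nabla\log J|^2-\|\nabla G\|_G^2.$$

\begin{lemma}\label{lem.kato}
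If $\Ric\ge-\kappa g$, then on $\{J>0\}$ we have, for positive dimensional constants $C,C'$,
$$J|H|^2\le C(\Delta J+k\kappa J)-C'JQ.$$
\end{lemma}

\begin{proof}
Set $D:=|H|^2-\frac14\|\nabla G\|_G^2$. The Bochner formula gives
$$\Delta\log J=\tfrac12\tr(G^{-1}\Delta G)-\tfrac12\|\nabla G\|^2_G=|H|^2+\tr_{N^\perp}\Ric-\tfrac12\|\nabla G\|_G^2,$$
so that $J^{-1}\Delta J=D+\frac14Q+\tr_{N^\perp}\Ric$. Also $|H|^2=D+|\nabla\log J|^2-\frac14Q$. It therefore suffices to show that $|\nabla\log J|^2\le CD$.

At a given point, normalize $G=I$ and complete $\nabla v^1,\dots,\nabla v^k$ to an orthonormal basis. Let $v^a_{bc}$ be the components of the Hessians. Then $\nabla_cG_{ab}=v^a_{bc}+v^b_{ac}$, so $D$ is a nonnegative quadratic form on the space of $k$-tuples of symmetric trace-free matrices. If $D=0$, then $v^a_{bc}$ vanishes unless $b,c\le k$, and it is symmetric in all three indices. In that case $\nabla_c\log J=\sum_av^a_{ac}$ vanishes for $c>k$, and equals $\Delta v^c=0$ for $c\le k$. Thus $\nabla\log J$ vanishes on the kernel of $D$, which proves the claim.
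\end{proof}

For $n=3$ we have $Q=0$, and this is the refined Kato inequality. For $n\ge4$ the function $Q$ has no sign.

\section{Liminf inequality}\label{sec.liminf}

\subsection{Reduction to a flat cone}\hfill\\
We deduce Theorem \ref{thm.liminf} from the following special case. We use coordinates $(z,\rho,\theta)$ on $\R^k\times C_\alpha$, and call $\{\rho=0\}$ the \emph{axis}.

\begin{proposition}\label{prop.cone}
Suppose that $(M^n_j,g_j,p_j)\to(\R^k\times C_\alpha,0)$ without collapsing, with $\Ric_{g_j}\ge-\kappa_jg_j$ and $0\le\kappa_j\to0$. If $(R_{g_j}+n\kappa_j)\dvol_{g_j}\rightharpoonup^*\mu_\infty$, then $\mu_\infty\ge4\pi(1-\alpha)\cH^k\mres\{\rho=0\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.liminf}]
We may assume that the $\liminf$ is a finite limit. Along a subsequence, the nonnegative measures $(R_{g_j}+n\lambda)\dvol_{g_j}$ then converge on $\{\varphi>0\}$ to a Radon measure $\mu'$, and $\int\varphi\,d\mu'$ is at most that limit. We claim that
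\begin{equation}\label{density}
\limsup_{r\to0}\frac{\mu'(B_r(x))}{\omega_kr^k}\ge4\pi(1-\Theta(x))
\end{equation}
at each $x\in\cS\cap\{\varphi>0\}$ having $\R^k\times C_{\Theta(x)}$ as a tangent cone, and hence $\cH^k$-a.e.\ on this set. Indeed, if the left-hand side is finite, then along a sequence of scales producing this cone the rescalings of $r^{-k}\mu'$ subconverge to a measure $\mu_\infty$. A diagonal sequence of rescalings of the $M_j$ satisfies the hypotheses of Proposition \ref{prop.cone} with this $\mu_\infty$, and \eqref{density} follows.

In any metric space, if the upper $k$-density of a Radon measure is at least $t$ on a Borel set $E$, then the measure of $E$ is at least $t\cH^k(E)$ \cite[Theorem 2.4.3]{AT}. Thus \eqref{density} gives the first assertion. The second follows since $\cH^n(\cS)=0$.
\end{proof}

The rest of this section proves Proposition \ref{prop.cone}. We drop the index $j$, always take $j$ large, and write $o(1)$ for quantities tending to $0$ as $j\to\infty$. Balls of radius $r\le2$ centered in $B_2(p)$ have volume comparable to $r^n$.

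\subsection{The bad balls}\hfill\\
Choose $o(1)$-splitting maps $v:B_2(p)\to\R^k$ converging to $z$. By Theorem \ref{thm.CN}, there are $\epsilon_j,\delta_j\to0$ such that item (2) of that theorem holds with these parameters and
\begin{equation}\label{higher}
\delta_j^{-1}\sum_{\ell\le k}\big|\Delta|\omega^\ell|\big|(B_{3/2}(p))\to0.
\end{equation}
In particular $\sup_{x\in B_1(p)}s_x^{\delta_j}\to0$.

Let $\epsilon_0=\epsilon_0(n,\alpha)>0$ be a small constant, to be fixed in Proposition \ref{prop.energy}, and let $\delta_0:=\delta(n,\epsilon_0)$ be given by Theorem \ref{thm.chart}. The \emph{regularity radius}
$$\rr(x):=\sup\{r\le\tfrac12\mid\vol(B_s(y))\ge(1-\delta_0)\omega_ns^n\text{ whenever }d(x,y)+s\le r\}$$
is positive and $1$-Lipschitz. By volume convergence and the Bishop--Gromov inequality, it is bounded below at any definite distance from the axis. For $x\in B_{1/2}(p)$, set $s_x:=s_x^{\delta_j}$ if this number exceeds $\rr(x)/200$, and $s_x:=0$ otherwise. Then
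\begin{align}
&v\text{ is $\epsilon_j$-split on }B_r(x)\quad\text{for }\max\{s_x,\rr(x)/200\}\le r\le\tfrac12,\label{S1}\\
&v\text{ is $\epsilon_0$-split on }B_r(x)\quad\text{for }s_x\le r\le\tfrac12,\ r>0.\label{S2}
\end{align}
When $s_x=0$, the second statement uses Theorem \ref{thm.chart} at scale $\rr(x)/100$, which also gives $J(x)>0$.

By Vitali's lemma there are finitely many disjoint \emph{bad balls} $B_{s_i}(x_i)$, with $s_i=s_{x_i}>0$, such that
\begin{equation}\label{vitali}
s_x>0\quad\Longrightarrow\quad s_x\le2s_i\ \text{ and }\ d(x,x_i)<3s_i\quad\text{for some }i.
\end{equation}
Since $\rr(x_i)\le200s_i\to0$, these balls converge to the axis. Write $G_i:=\bar G(x_i,s_i)$ and $J_i:=\sqrt{\det G_i}$.

For each $i$, the inequality in \eqref{sing.scale} fails at $x_i$ for some $\ell$ and some $r\in[s_i/2,s_i]$. Since $J\le C|\omega^\ell|$, this gives $|\Delta|\omega^\ell||(B_{s_i}(x_i))\ge c\,\delta_jJ_is_i^k$. Summing and using \eqref{higher}, as in \cite{CN}, we obtain
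\begin{equation}\label{content}
\sum_iJ_is_i^k\to0.
\end{equation}

\subsection{The energy of the Higgs field}\hfill\\
In this subsection, constants $C$ depend only on $n$ and $\alpha$.

\begin{proposition}\label{prop.energy}
If $\epsilon_0$ is small enough, then
$$\int_{B_{1/8}(p)\setminus\bigcup_iB_{5s_i}(x_i)}J|H|^2\to0.$$
\end{proposition}

By Lemma \ref{lem.kato}, we need $JQ$ to have an almost nonnegative integral. The quadratic form $(\tr U)^2-|U|^2$ which defines $Q$ is nonnegative on positive semidefinite matrices. The derivatives $\nabla_cG$ need not be semidefinite, but $\Delta G$ almost is, and the heat flow allows us to trade one for the other.

\begin{proof}
\emph{Step 1: a monotone deformation of $G$.} The matrix
$$\nu_{ab}:=\langle\nabla^2v^a,\nabla^2v^b\rangle+(\Ric+\kappa g)(\nabla v^a,\nabla v^b)$$
is positive semidefinite, and $\Delta G=2\nu-2\kappa G$. Let $\xi$ be a smooth cutoff with bounded gradient and Laplacian, equal to $1$ on $B_1(p)$ and supported in $B_{3/2}(p)$. Set $\sigma:=\xi\nu$. Testing the equation for $G$ against cutoffs, we find
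\begin{equation}\label{sigma}
\|\sigma\|_{L^1}\to0,\qquad\int_{B_r(x)}\sigma\le C\epsilon_0r^k\bar G(x,r)\quad\text{for }s_x\le r\le\tfrac14,
\end{equation}
where the second bound uses \eqref{S2}. Define
$$A(x,t):=G(x)+2\int_0^tP_s\sigma(x)\,ds,\qquad f:=\sqrt{\det A},\qquad\vartheta:=t\tr(A^{-1}\dot A),$$
where $\dot A=\partial_tA$. On $B_1(p)$ we have
\begin{equation}\label{flow}
\dot A=2P_t\sigma\ge0,\qquad\Delta A=\dot A-2\kappa G,\qquad G\le A,
\end{equation}
as well as the representation
$$A=P_t(\xi G)+2\kappa\int_0^tP_s(\xi G)\,ds-\int_0^tP_s(G\Delta\xi+2\langle\nabla\xi,\nabla G\rangle)\,ds.$$
For $x\in B_{1/2}(p)$ and $t\le2$, the last term and its gradient are $O(t^{10})$ by \eqref{heat}. It follows that $A\le CI$ and $|\nabla A(\cdot,1)|\le C$ there. The definition of $A$ and \eqref{heat} show that $\nabla A(\cdot,1)\to0$ in $L^1(B_{1/2}(p))$. Hence
\begin{equation}\label{top}
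\int_{B_{1/2}(p)}|\nabla A(\cdot,1)|^2\to0.
\end{equation}

Call $(x,t)\in B_{1/2}(p)\times(0,2]$ \emph{admissible} if $\sqrt t\ge s_x$. By \eqref{doubling} and \eqref{S2}, we have $\bar G(x,2r)\le2\bar G(x,r)$ and $\bar G(x,r)\ge c\,rI$ for $s_x\le r\le\frac14$. Split the heat kernel integrals into dyadic annuli around $x$, and use \eqref{heat}, \eqref{sigma} and the representation above. For a small $t_0=t_0(n,\alpha)$, at admissible points with $t\le t_0$ we obtain
\begin{equation}\label{comparable}
C^{-1}\bar G(x,\sqrt t)\le A(x,t)\le C\bar G(x,\sqrt t),\qquad t\dot A(x,t)\le C\epsilon_0\bar G(x,\sqrt t).
\end{equation}
For $t_0\le t\le2$ we have $A\ge cI$ by monotonicity, while $\dot A=o(1)$. Therefore, at all admissible points,
\begin{equation}\label{slow}
\vartheta(x,t)\le\epsilon_1:=C\epsilon_0,\qquad A(x,t)\le A(x,s)\le(s/t)^{\epsilon_1}A(x,t)\quad\text{for }t\le s\le2.
\end{equation}
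We assume that $\epsilon_1\le\frac1{20}$, and write $\|\cdot\|$ for $\|\cdot\|_{A(x,t)}$.

Since $\sigma\ge0$, the gradient bound in \eqref{heat} gives $\pm\nabla_e\dot A(x,s)\le Cs^{-1/2}\dot A(x,2s)$ for unit vectors $e$. We integrate this over $s\in[t,1]$ and use \eqref{slow}. At admissible points with $t\le1$ we get
\begin{equation}\label{gradA}
t\|\nabla A\|^2\le Ct^{9/10}|\nabla A(x,1)|^2+Cm^2,\qquad m(x,t):=\int_t^1\Big(\frac ts\Big)^{9/20}\vartheta(x,2s)\,\frac{ds}s\le1.
\end{equation}

\emph{Step 2: the error terms.} Let $\psi_0$ be a cutoff equal to $1$ on $B_{1/8}(p)$ and supported in $B_{1/4}(p)$, and set
$$\psi(x,t):=\psi_0(x)\min\Big\{1,\ \min_i\big(s_i^{-1}\max\{d(x,x_i),\sqrt t\}-4\big)_+\Big\}.$$
This function is Lipschitz and nondecreasing in $t$. By \eqref{vitali}, the points of its support with $0<t\le2$ are admissible, and $G>0$ on the support of $\psi(\cdot,0)$. Moreover,
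$$|\nabla\psi|^2+|\dot\psi|\le C+C\sum_is_i^{-2}\mathbf 1_{\mathcal Q_i},\qquad\mathcal Q_i:=B_{5s_i}(x_i)\times[0,25s_i^2].$$
Write $\iint$ for the integral over $\{\psi>0,\ 0<t<1\}$, and set $\mathcal I:=\iint\psi^2f\vartheta^2t^{-2}$, which is finite for each $j$. We claim that
\begin{gather}
\iint(|\nabla\psi|^2+|\dot\psi|)f\|\nabla A\|^2\to0,\label{err1}\\
\iint\psi^2f\,(1+\|\nabla A\|^2)\,\frac\vartheta t\le C\epsilon_1\mathcal I+o(1).\label{err2}
\end{gather}

By \eqref{slow}, $\vartheta(x,s)\le Cs^{1-\epsilon_1}\tr\dot A(x,s)$ at admissible points. Hence
\begin{equation}\label{theta.L1}
\int_{\{\psi(\cdot,t)>0\}}\vartheta(x,s)\,dx\le Cs^{1/4}\|\sigma\|_{L^1}\qquad\text{for }t\le s\le2.
\end{equation}
The integral of $m(\cdot,t)$ over the same set is then at most $Ct^{1/4}\|\sigma\|_{L^1}$. With \eqref{gradA} and \eqref{top}, this gives $\iint f\|\nabla A\|^2\to0$.

Next let $(x,t)\in\mathcal Q_i$ with $\psi(x,t)>0$. By \eqref{comparable} and \eqref{doubling}, the matrix $A(x,25s_i^2)$ is comparable to $G_i$. Thus $f(x,t)\le CJ_i$, and \eqref{slow} gives
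$$\vartheta(x,s)\le C(s_i^2/s)^{\epsilon_1}\,s\tr(G_i^{-1}\dot A(x,s))\qquad\text{for }t\le s\le25s_i^2.$$
For these $s$, the semigroup property, the lower bound in \eqref{heat} and \eqref{comparable} give
$$\fint_{B_{5s_i}(x_i)}\dot A(\cdot,s)\le C\dot A(x_i,s+s_i^2)\le Cs_i^{-2}G_i.$$
For larger $s$ we just use $\vartheta\le1$. We conclude that the integral of $\vartheta(\cdot,s)$ over $B_{5s_i}(x_i)\cap\{\psi(\cdot,t)>0\}$ is at most $Cs_i^n(s/s_i^2)^{1/4}$ for all $s\in[t,2]$. By \eqref{gradA}, the integral of $t\|\nabla A\|^2$ over the same set is at most $Cs_i^n(t/s_i^2)^{1/4}$. So $\mathcal Q_i$ contributes at most $CJ_is_i^k$ to \eqref{err1}, and \eqref{err1} follows from \eqref{content}.

For \eqref{err2}, the estimate \eqref{gradA} and Young's inequality give
$$(1+\|\nabla A\|^2)\frac\vartheta t\le Ct^{-11/10}\vartheta+C\,\frac{m^3+\vartheta^3}{t^2}.$$
The first term contributes $o(1)$ by \eqref{theta.L1}, and the term with $\vartheta^3$ contributes at most $C\epsilon_1\mathcal I$. Since $\frac9{20}>\frac5{12}$, H\"older's inequality gives $m^3\le C\int_t^1(t/s)^{5/4}\vartheta(x,2s)^3\frac{ds}s$. As $\psi^2f$ is nondecreasing in time, for each $x$ Fubini's theorem yields
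$$\int_0^1\psi^2f\,\frac{m^3}{t^2}\,dt\le C\int_0^2\psi^2f\,\frac{\vartheta^3}{t^2}\,dt.$$
After integration in $x$, the right-hand side is at most $C\epsilon_1\mathcal I+o(1)$. This proves \eqref{err2}.

\emph{Step 3: two energies.} Consider the bilinear forms
$$b_1(U,U'):=\tr(A^{-1}UA^{-1}U'),\qquad b_2(U,U'):=\tr(A^{-1}U)\tr(A^{-1}U')-b_1(U,U').$$
Since $\dot A\ge0$, we have $\|\dot A\|\le\vartheta/t$ and
$$b_1(\dot A,\dot A)\ge\frac{\vartheta^2}{kt^2},\qquad b_2(\dot A,\dot A)\ge0.$$
For $\ell=1,2$ set $E_\ell(t):=\int\psi^2f\sum_cb_\ell(\nabla_cA,\nabla_cA)$. Differentiate in $t$, integrate by parts, and use \eqref{flow}. The result is
$$\Big|E_\ell'+2\int\psi^2fb_\ell(\dot A,\dot A)\Big|\le C\int f\Big(\psi^2(\kappa+\|\nabla A\|^2)\frac\vartheta t+\psi|\nabla\psi|\,\|\nabla A\|\frac\vartheta t+\psi|\dot\psi|\,\|\nabla A\|^2\Big).$$
The middle term in the parentheses is at most $\epsilon_1\psi^2\vartheta^2t^{-2}+\epsilon_1^{-1}|\nabla\psi|^2\|\nabla A\|^2$. Also $E_\ell(1)\to0$ by \eqref{top}. Integrating over $[0,1]$ and using \eqref{err1} and \eqref{err2}, we find
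$$E_1(0)\ge\Big(\frac2k-C\epsilon_1\Big)\mathcal I-o(1),\qquad E_2(0)\ge-C\epsilon_1\mathcal I-o(1).$$
Now $E_1(0)\le4\int\psi^2J|H|^2$ and $E_2(0)=\int\psi^2JQ$, with $\psi$ evaluated at $t=0$. For small $\epsilon_1$ it follows that
$$\int\psi^2JQ\ge-C\epsilon_1\int\psi^2J|H|^2-o(1).$$
By Lemma \ref{lem.kato} and \eqref{higher}, we arrive at $\int\psi^2J|H|^2\le C\epsilon_1\int\psi^2J|H|^2+o(1)$. The integral is finite for each $j$, so it tends to $0$ once $\epsilon_0$ is fixed small enough.
\end{proof}

\subsection{The topology of the slices}\hfill\\
Next we construct cutoffs around the bad balls, and show that they remove all the genus of the slices.

\begin{lemma}\label{lem.compact}
There are $C_1\ge10$ and $0<r_0\le\frac1{20C_1}$ such that the following hold for all large $j$, whenever $x\in B_{1/2}(p)$ and $\max\{s_x,\rr(x)/200\}\le r\le r_0$.
\begin{enumerate}
\item There is a smooth $\phi:M\to[0,1]$, equal to $1$ on $B_{10r}(x)$ and supported in $B_{C_1r}(x)$, with $|\nabla\phi|\le C_1/r$ and $\int|\nabla^2\phi|\le C_1r^k$, which is locally a function of $v$ on $\{\rr<r/C_1\}$.
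\item If $z$ is a regular value of $v$, every loop in $\Sigma_z\cap B_r(x)$ is homologous in $\Sigma_z$ to a sum of loops, each contained in a ball $B_{r/2}(x')$ with $x'\in B_{C_1r}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Arguing by contradiction, it suffices to take any sequence of such pairs $(x,r)$ with $j\to\infty$ and $r\to0$, and to prove both statements along a subsequence with some fixed $C_1$. Rescale so that $r=1$. Let $\tilde v=T(v-v(x))$ be the normalization of $v$ on $B_1(x)$. By \eqref{S1}, $\tilde v$ is $o(1)$-splitting on every ball of fixed radius about $x$. So we may assume that $(M,x)\to(\R^k\times Y,(0,y_0))$, with $\tilde v$ converging to the first projection.

The factor $Y$ is a noncollapsed $\mathrm{RCD}(0,2)$ space, hence an Alexandrov surface of nonnegative curvature \cite{LS}. It has no boundary \cite{CC97} and it has quadratic area growth, so it is homeomorphic to the plane. Its total curvature is at most $2\pi$, so the set $Y_0$ of points with density at most $1-\delta_0/2$ is finite. Near any compact subset of $\R^k\times(Y\setminus Y_0)$, the radius $\rr$ is bounded below, and Theorem \ref{thm.chart} applies to $\tilde v$ at a definite scale.

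For (1), choose $20<\tau_1<\tau_2$ such that $\{\tau_1\le d(y_0,\cdot)\le\tau_2\}$ avoids $Y_0$. Take cutoffs $\phi'$ with uniformly bounded supports, gradients and Laplacians, which on $\{|\tilde v|\le20\}$ pass from $1$ to $0$ within this annulus. Their Hessians are bounded in $L^2$ by the Bochner formula. Then $\phi:=\phi'\cdot\phi''(\tilde v)$ works, where $\phi''$ is a cutoff on $\R^k$ equal to $1$ on $B_{11}$ and supported in $B_{20}$.

For (2), let $\Sigma$ be the slice and $\gamma$ the loop. We may assume that the value of $\tilde v$ on $\Sigma$ converges to some $z_\infty$, and we identify $\{z_\infty\}\times Y$ with $Y$. In the charts of Theorem \ref{thm.chart}, $\Sigma$ is an affine plane. Hence every point of $Y\setminus Y_0$ is a limit of points of $\Sigma$, and two sequences in $\Sigma$ with the same limit in $Y\setminus Y_0$ are joined in $\Sigma$ by paths of diameter $o(1)$. By subdivision, every path in $Y\setminus Y_0$ is then a uniform limit of paths in $\Sigma$, with any prescribed approximations of its endpoints.

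Choose a closed disk in $Y$ containing $B_2(y_0)$, with a triangulation whose faces have diameter less than $\frac1{100}$ and whose $1$-skeleton $\Gamma$ avoids $Y_0$. Approximate the inclusion of $\Gamma$ by maps $\iota:\Gamma\to\Sigma$.

We may assume that $\gamma$ has diameter at least $\frac14$. We claim that, for large $j$, every point $q\in\gamma$ is joined within $\Sigma\cap B_{1/20}(q)$ to the image of a vertex. It suffices to check this along a convergent sequence of points $q$. After moving along $\gamma$ within distance $\frac1{100}$, we may assume that their limit is not in $Y_0$. Join the limit to a vertex by a path in $Y\setminus Y_0$ of diameter less than $\frac1{50}$, and approximate this path. The claim follows.

Now cut $\gamma$ into arcs of diameter less than $\frac1{100}$, and join their endpoints to vertices as in the claim. Consecutive vertices are at distance less than $\frac18$, so they are joined in $\Gamma$ by a path of diameter less than $\frac16$. Thus $\gamma$ differs from $\iota(\gamma')$, for some loop $\gamma'$ in $\Gamma$, by a sum of loops lying in balls of radius $\frac12$. Finally, $\gamma'$ is a sum of boundaries of faces, and their images under $\iota$ also lie in such balls. All these balls stay at a bounded distance from $x$.
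\end{proof}

Let $\phi_i$ be the function given by Lemma \ref{lem.compact} for $(x_i,s_i)$, and set
$$\chi:=\prod_i(1-\phi_i).$$

\begin{lemma}\label{lem.planar}
For every regular value $z$, the surface $\Sigma_z\cap B_{r_0}(p)\cap\{\chi>0\}$ is orientable and has genus zero.
\end{lemma}

\begin{proof}
Consider a loop in $\Sigma_z\cap B_r(x)$, with $r\le r_0$. If $r>\max\{s_x,\rr(x)/100\}$, we subdivide it using Lemma \ref{lem.compact}(2). Otherwise there are two cases. If $s_x=0$, the loop is null-homologous in $\Sigma_z$, by Theorem \ref{thm.chart}(2) at scale $\rr(x)/100$. If $s_x>0$, then $r\le2s_x$, and by \eqref{vitali} the loop lies in $\{\chi=0\}$.

Start this procedure with a loop in $B_{r_0}(p)$. The centers stay in $B_{2C_1r_0}(p)\subset B_{1/2}(p)$, where $\rr$ has a positive lower bound, so the procedure terminates. Hence every loop in the given surface is homologous in $\Sigma_z$ to a cycle disjoint from that surface. The intersection form of the surface modulo $2$ therefore vanishes, which is the assertion.
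\end{proof}

From now on, constants may also depend on $C_1$. Let $b(z,\tau)$ be the number of circles in $\Sigma_z\cap\{\chi=\tau\}$, and let $k_g$ denote geodesic curvature within the slices.

\begin{lemma}\label{lem.inner}
We have
$$\int_{\R^k}\int_0^1\Big(b(z,\tau)+\int_{\Sigma_z\cap\{\chi=\tau\}}|k_g|\Big)\,d\tau\,dz\to0,\qquad\int J|H||\nabla\chi|\to0.$$
\end{lemma}

\begin{proof}
Apply \eqref{JH} to the normalization of $v$ on $B_{2C_1s_i}(x_i)$. By \eqref{S1}, we get
\begin{equation}\label{local}
J\le CJ_i\ \text{ on }B_{2C_1s_i}(x_i),\qquad\int_{B_{2C_1s_i}(x_i)}J|H|\le CJ_is_i^{n-1}.
\end{equation}
Together with \eqref{content}, this proves the second assertion.

Write $\nabla_\Sigma$ for intrinsic derivatives along the slices. Those of $\phi_i$ vanish outside $\mathcal E_i:=\spt\phi_i\cap\{\rr\ge s_i/C_1\}$. On $\mathcal E_i$ we also have $\rr\le(200+C_1)s_i$. So the sets $\mathcal E_i$ through a given point have radii $s_i$ comparable to $\rr$, and their number is bounded because the bad balls are disjoint. Consequently
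$$|\nabla_\Sigma\chi|\le\frac C\rr,\qquad|\nabla^2_\Sigma\chi|\le C\sum_i\mathbf 1_{\mathcal E_i}\big(|\nabla^2\phi_i|+s_i^{-1}|H|+s_i^{-2}\big).$$
On level curves of $\chi$ we have $|k_g|\le|\nabla_\Sigma^2\chi|/|\nabla_\Sigma\chi|$. By the coarea formula and \eqref{local}, the contribution of $|k_g|$ is at most $\int J|\nabla^2_\Sigma\chi|\le C\sum_iJ_is_i^k$.

To count the circles, cover each $\mathcal E_i$ by a bounded number of balls $B$ of radius $s_i/(200C_1)$ centered in $\mathcal E_i$. On $5B$ we have $\rr\ge s_i/(2C_1)$, and Theorem \ref{thm.chart} provides a chart $u_B$ in which the slices are affine planes. For regular values $z$ and $\tau$, each circle meets one of these balls $B$.

If the circle leaves $2B$, its length in $2B$ is at least $cs_i$. Otherwise it bounds a disk in $\Sigma_z\cap5B$. On this disk $\nabla_\Sigma u_B^{k+1}$ has no zeros, so it determines an orthonormal frame, whose connection form is $O(|H_{u_B}|)$. By the Gauss--Bonnet and Stokes theorems, the integral of $|k_g|+C|H_{u_B}|$ over the circle is then at least $2\pi$. In both cases we obtain
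$$b(z,\tau)\le C\int_{\Sigma_z\cap\{\chi=\tau\}}|k_g|+C\sum_i\sum_B\int_{\Sigma_z\cap\{\chi=\tau\}\cap2B}\big(|H_{u_B}|+s_i^{-1}\big).$$
Integrate in $\tau$ and $z$. By the coarea formula, \eqref{local} and Theorem \ref{thm.chart}(3), the last sum contributes at most
$$C\sum_i\sum_BJ_is_i^{-1}\int_{2B}\big(|H_{u_B}|+s_i^{-1}\big)\le C\sum_iJ_is_i^k.$$
The first assertion now follows from \eqref{content}.
\end{proof}

\subsection{Liminf inequality: proof on the flat cone}\hfill\\
It remains to provide the slices with an outer boundary. Put $r_1:=r_0/10$ and fix $0<r_2\le r_1$. Let $\mathcal A\subset B_{r_0}(p)$ be open sets converging to $\{|z|<3r_1,\ r_2/2<\rho<4r_2\}$. Constants may now depend on $r_2$.

\begin{lemma}\label{lem.outer}
There are smooth functions $w$ on $\mathcal A$ converging uniformly to $\rho^2/2$, with $|\nabla w|\le C$ and $\int_{\mathcal A}|\nabla^2w-\Pi|^2\to0$. They can be chosen so that $(v,w)$ is a submersion, whose fibers over $B_{2r_1}\times(r_2^2/4,4r_2^2)$ are single circles.
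\end{lemma}

\begin{proof}
Since the limit is a metric cone, \cite{CC96} provides functions $h$ on $B_1(p)$ with $\Delta h=n$, $|\nabla h|\le C$ and $\int|\nabla^2h-g|^2\to0$, converging uniformly to $(|z|^2+\rho^2)/2$. Set $y:=h-|v|^2/2$. Then $y\to\rho^2/2$, and $\nabla^2y-\Pi\to0$ in $L^2$ near $\mathcal A$. As $\Delta y=n-\tr G$ is bounded, the gradients converge strongly \cite{Honda}, so $|\nabla y|^2-2y\to0$ in $L^2$.

It follows that, near $\mathcal A$, the function $\Delta\log y$ is bounded and tends to $0$ in $L^2$. Cut it off outside a neighborhood of $\mathcal A$, and let $h'$ solve the Poisson equation on $B_1(p)$ with this right-hand side and zero boundary values. Then $h'\to0$ uniformly and in $W^{1,2}$, with locally bounded gradient. By the Bochner formula, $\nabla^2h'\to0$ in $L^2_{loc}$. Thus $w:=ye^{-h'}$ satisfies the stated estimates, and $\log w$ is harmonic near $\mathcal A$.

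The limit of $(v,\log w)$ is the smooth submersion $(z,\log(\rho^2/2))$ on a flat region. By the convergence just proved, $(v,\log w)$ is $\delta_0$-split on all balls of a small fixed radius centered in $\mathcal A$. Theorem \ref{thm.chart} shows that it is a submersion.

Over $B_{2r_1}\times(r_2^2/4,4r_2^2)$ the map $(v,w)$ is proper, hence a trivial fibration. Any two points of one fiber lie near the same circle of the limit, so they can be joined within the total space by a chain of short geodesics. The total space is therefore connected, and so are the fibers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.cone}]
Let $\eta_0$ be a smooth function equal to $1$ on $(-\infty,r_2^2/2]$ and to $0$ on $[2r_2^2,\infty)$, with negative derivative in between. On $B_{r_0}(p)\cap\{|v|<2r_1\}$ let $\eta:=\eta_0(w)$, extended by $1$ near the axis and by $0$ far from it. Fix $0\le\zeta\in C_c^\infty(B_{r_1})$ and set $\Psi:=\zeta(v)\eta\chi$. This function is supported in the region of Proposition \ref{prop.energy}.

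We have $J\le1+o(1)$, and the lower Ricci bound gives $R+n\kappa\ge\max\{\tr_N\Ric,0\}$. Using Lemma \ref{lem.euler}, Proposition \ref{prop.energy}, Lemma \ref{lem.inner} and the coarea formula, we obtain
\begin{equation}\label{final1}
(1+o(1))\int\zeta(v)\eta\,(R+n\kappa)\ge\int\Psi J\tr_N\Ric=2\int\zeta(z)\int_{\Sigma_z}\eta\chi K\,dz+o(1).
\end{equation}

The functions $\phi_i$ are supported near the axis, so $\chi=1$ on $\mathcal A$. For almost every $z\in B_{r_1}$ and $\tau\in(0,1)$, the compact surface $\Sigma_z\cap\{\eta\chi\ge\tau\}$ is therefore bounded by the circle $\{\eta=\tau\}$ and at most $b(z,\tau)$ further circles. By Lemma \ref{lem.planar}, its Euler characteristic is at least $1-b(z,\tau)$. We apply the Gauss--Bonnet theorem and integrate in $\tau$ and $z$. By Lemma \ref{lem.inner},
\begin{equation}\label{final2}
\int\zeta(z)\int_{\Sigma_z}\eta\chi K\,dz\ge2\pi\int\zeta-\int\zeta(z)\int_0^1\int_{\Sigma_z\cap\{\eta=\tau\}}k_g\,d\tau\,dz-o(1).
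\end{equation}
If $\mathbf t$ is the unit tangent to the circles $\{\eta=\tau\}$, then
$$k_g|\nabla_\Sigma w|=\nabla_\Sigma^2w(\mathbf t,\mathbf t)=1+O(|\nabla^2w-\Pi|+|H|).$$
By the coarea formula and Lemma \ref{lem.outer}, the triple integral in \eqref{final2} equals
$$\int\zeta(v)|\eta_0'(w)|J+o(1)\ \longrightarrow\ \int_{\R^k}\zeta\cdot\int_{C_\alpha}|\eta_0'(\rho^2/2)|=2\pi\alpha\int_{\R^k}\zeta.$$
Combining this with \eqref{final1} and \eqref{final2}, we get
$$\int\zeta(z)\,\eta_0(\rho^2/2)\,d\mu_\infty\ge4\pi(1-\alpha)\int_{\R^k}\zeta.$$
Letting $r_2\to0$ proves the inequality near the origin. Any point of the axis can be taken as the origin, so the proof is complete.
\end{proof}

\section{Recovery sequences}\label{sec.recovery}

Theorems \ref{thm.recovery} and \ref{thm.infinity} both follow from one local construction. For $0\le a\le1$, set
\begin{equation}\label{ea}
e_\alpha(a):=4\pi\alpha\int_0^{\log(1/\alpha)}e^{(1+a)\gamma}\,d\gamma=4\pi\,\frac{\alpha^{-a}-\alpha}{1+a}.
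\end{equation}
This function increases from $e_\alpha(0)=4\pi(1-\alpha)$ to $e_\alpha(1)=2\pi(\alpha^{-1}-\alpha)$.

\begin{proposition}\label{prop.smooth}
Let $g$ have an edge of angle $2\pi\alpha$ along $Z$, which need not be compact. Let $a:Z\to(0,1)$ be smooth and $\delta:Z\to(0,1)$ continuous. Every neighborhood of $Z$ contains a tube $U=\{\rho<\rho_0(z)\}$ for which there is a smooth metric $\tilde g$ on $X$ with the following properties:
\begin{enumerate}
\item $g\le\tilde g\le\alpha^{-2}g$, and $\tilde g=g$ outside $U$;
\item at each point of $U\setminus Z$, the least Ricci eigenvalue of $\tilde g$ is at least that of $g$ minus $\delta(z)$;
\item the push-forward of $R_{\tilde g}\dvol_{\tilde g}\mres U$ under the projection $U\to Z$ has a density, with respect to $\dvol_{g_0}$, which differs from $e_\alpha(a)$ by at most $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
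Fix a small smooth function $0<\rho_0\le\frac12$ on $Z$. Let $\psi(z,\rho)$ be a cutoff supported in $U$ and equal to $1$ on $\{\rho\le\rho_0/2\}$. We write $D$ for derivatives along $Z$, a prime for $\partial_\rho$, and a dot for $\rho\partial_\rho$.

Let $\epsilon:Z\to(0,1)$ be smooth, with $|D\epsilon|+|D^2\epsilon|\le\epsilon^{3/4}$. Such a function exists below any prescribed positive continuous function: take the eighth power of a combination, with small positive coefficients, of a partition of unity. In what follows $c$ and $C$ denote positive continuous functions on $Z$, independent of $\epsilon$. Define
$$\varrho:=\exp\Big(-\frac{\alpha^{-3}-1}\epsilon\Big),\qquad r:=\sqrt{\rho^2+\varrho^2},\qquad e^{3\gamma}:=1+\epsilon\psi\log\frac1r,$$
and, in the notation of \eqref{edge},
\begin{equation}\label{gtilde}
\tilde g:=d\rho^2+e^{2a\gamma/k}g_\rho+\alpha^2e^{2\gamma}F^2d\theta^2.
\end{equation}
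The function $\gamma$ is smooth in $(z,\rho^2)$, takes values in $[0,\log(1/\alpha)]$, and equals $\log(1/\alpha)$ on $Z$. Hence $\tilde g$ is smooth across $Z$ and satisfies (1).

On $\{\rho\ge\rho_0/2\}$ the metrics $g$ and $\tilde g$ differ by $O(\epsilon^{3/4})$ in $C^2$, which is harmless for (2) and (3). So we work where $\psi=1$. With $y:=\rho^2/r^2$, direct differentiation gives
\begin{equation}\label{gamma}
-\dot\gamma=\tfrac13\epsilon e^{-3\gamma}y,\qquad-\ddot\gamma=3\dot\gamma^2+\tfrac23\epsilon e^{-3\gamma}y(1-y).
\end{equation}
To estimate derivatives along $Z$, set
$$\eta:=\epsilon^{2/3}\ \text{ where }r\ge\epsilon^{10},\qquad\eta:=\epsilon^{-4}\ \text{ where }r<\epsilon^{10}.$$
We have $|D\log r|+|D^2\log r|\le C\epsilon^{-4}\varrho^2/r^2$ and $\log(1/r)\le C/\epsilon$. It follows that
\begin{equation}\label{zder}
|\gamma|+|D\gamma|+|D^2\gamma|\le C\eta,\qquad|\gamma'|+|D\gamma'|+\rho^{-1}|D\gamma|\le C\eta/r.
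\end{equation}
For the last term, when $\rho\le\varrho$, we integrate $D\gamma'$ and use that $D\gamma=0$ on $Z$.

Recall that a metric $d\rho^2+m_\rho$ with shape operator $S=\frac12m_\rho^{-1}m_\rho'$ has
\begin{gather*}
\Ric(\partial_\rho,\partial_\rho)=-\tr S'-\tr S^2,\qquad\Ric(\partial_\rho,\cdot)|_{\partial_\rho^\perp}=\dive_{m_\rho}S-d\tr S,\\
\Ric|_{\partial_\rho^\perp}=\Ric_{m_\rho}-S'-(\tr S)S.
\end{gather*}
For $g$, both $g_\rho$ and $F/\rho=1+O(\rho^2)$ are smooth and even in $\rho$. So $S$ is $O(\rho)$ along $Z$, and is $\rho^{-1}+O(\rho)$ in the $\theta$ direction. Passing to $\tilde g$ adds $a\gamma'/k$ and $\gamma'$ to these two blocks. Comparing components in corresponding orthonormal frames, we get
$$\Ric_{\tilde g}=\Ric_g+\operatorname{diag}(\Lambda_\rho,\Lambda_ZI_k,\Lambda_\theta)+\mathcal R,$$
where
\begin{align*}
\rho^2\Lambda_\rho&=-(1-a)\dot\gamma-(1+a)\ddot\gamma-(1+a^2/k)\dot\gamma^2,\\
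\rho^2\Lambda_Z&=\tfrac ak\big(-\ddot\gamma-(1+a)\dot\gamma^2\big),\\
\rho^2\Lambda_\theta&=-(1+a)\dot\gamma-\ddot\gamma-(1+a)\dot\gamma^2.
\end{align*}
The diagonal blocks of the remainder $\mathcal R$ come from the change in $\Ric_{m_\rho}$ and from products of $\gamma'$ with the $O(\rho)$ terms. By \eqref{zder} they are $O(\eta+\eta^2)$. The only other entries pair $\partial_\rho$ with $TZ$, and these are
$$O\big(|\gamma|+|D\gamma'|+|\gamma'|(1+|D\gamma|)+\rho^{-1}|D\gamma|\big)=O(\eta/r).$$

Since $0<a<1$, the formulas \eqref{gamma} give
$$\Lambda_\rho\ge c\,\epsilon r^{-2},\qquad\Lambda_\theta\ge c\,\epsilon r^{-2},\qquad\Lambda_Z\ge c\,\epsilon^2r^{-2}.$$
We absorb the mixed entries into $\frac12\Lambda_\rho$ by Young's inequality. The least Ricci eigenvalue then changes by at least
$$c\,\epsilon^2r^{-2}-C(\eta+\eta^2/\epsilon).$$
This is at least $-C\epsilon^{1/3}$ where $r\ge\epsilon^{10}$, and at least $c\epsilon^{-18}-C\epsilon^{-9}$ elsewhere. Thus (2) holds for small $\epsilon$.

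For (3), we take the trace and use $\dot\gamma^2\le-\ddot\gamma$ to get
\begin{align*}
R_{\tilde g}&=R_g+\rho^{-2}\big(-2\dot\gamma+O(|\ddot\gamma|)\big)+O(\eta+\eta^2),\\
\dvol_{\tilde g}&=\alpha e^{(1+a)\gamma}(1+O(\rho^2))\,\rho\,d\rho\,d\theta\,\dvol_{g_0}.
\end{align*}
Integrate over a normal disk. The term $R_g$ contributes less than $\delta/2$ if $\rho_0$ was chosen small. Since $\ddot\gamma\le0$, we have $\int|\ddot\gamma|\,d\rho/\rho\le\epsilon$. Also $\int(\eta+\eta^2)\rho\,d\rho\le C\epsilon^{2/3}$. Up to $O(\epsilon^{2/3})$, what remains is
$$-4\pi\alpha\int_0^{\rho_0/2}e^{(1+a)\gamma}\gamma'\,d\rho=e_\alpha(a)+O(\epsilon).$$
This proves (3) for small $\epsilon$.
\end{proof}

\begin{remark}
In the metric \eqref{gtilde}, the Jacobian $|\Phi|$ of the projection to $Z$ is $e^{-a\gamma}(1+O(\rho^2))$. Inserting this weight in the last integral turns $e_\alpha(a)$ into $4\pi(1-\alpha)$, for every $a$. So the weighted curvature always has the quantized value, and the whole excess comes from $(1-|\Phi|)R$.
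\end{remark}

\begin{proof}[Proof of Theorem \ref{thm.recovery}]
Choose smooth functions $a_j:Z\to(0,1)$ with $e_\alpha(a_j)\to e$ in $L^1(Z)$. Apply Proposition \ref{prop.smooth} with $a=a_j$, $\delta=\frac1{j+1}$ and tubes $U_j$ shrinking to $Z$, and call the resulting metrics $g_j$. They satisfy the stated metric and Ricci bounds.

Paths can be pushed off $Z$ at an arbitrarily small cost in length, so (1) implies that the distance functions converge locally uniformly. On $U_j$ the scalar curvature is bounded below, and the volume of $U_j$ tends to zero. Hence (3) gives $R_{g_j}\dvol_{g_j}\mres U_j\rightharpoonup^*e\,\cH^{n-2}\mres Z$. Outside $U_j$ we have $g_j=g$, and $R_g$ is bounded near $Z$. The theorem follows.
\end{proof}

\section{Scalar curvature at infinity}

We obtain Theorem \ref{thm.infinity} by smoothing an edge of infinite length.

\begin{proof}[Proof of Theorem \ref{thm.infinity}]
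Let $V<\alpha<1$, $b:=\sqrt{V/\alpha}$, and $h(t):=bt+(1-b)\tanh t$. In spherical coordinates on $\R^3$, consider
$$g:=dt^2+h(t)^2\big(d\varphi^2+\alpha^2\sin^2\!\varphi\,d\theta^2\big).$$
With the factor $\alpha^2$ removed, this is a smooth complete metric. Its sectional curvatures are positive, since $-h''/h$ and $(1-h'^2)/h^2$ are. Passing to Fermi coordinates about the vertical axis $Z\cong\R$, we see that $g$ has an edge of angle $2\pi\alpha$ along $Z$. Its Ricci curvature has a positive lower bound on each bounded set, and its asymptotic volume ratio is $\alpha b^2=V$. Moreover,
$$\frac1r\int_{\{t<r\}\setminus Z}R_g\,\dvol_g=\frac{4\pi\alpha}r\int_0^r\big(2(1-h'^2)-4hh''\big)\,dt\ \longrightarrow\ 8\pi(\alpha-V).$$

Apply Proposition \ref{prop.smooth}, with a tube $U\subset\{\rho<1\}$ so thin that $\int_U(1+R_g)\,\dvol_g<\infty$. Take $\delta$ tending to zero at infinity, and small enough that $\Ric_{\tilde g}>0$. The metric $\tilde g$ is complete because $\tilde g\ge g$.

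As $\tilde g$ is uniformly equivalent to $g$ and agrees with it outside $\{\rho<1\}$, its distance from the origin is $(1+o(1))t$ as $t\to\infty$. Hence its asymptotic volume ratio is $V$. Since $R_{\tilde g}>0$, item (3) of the proposition gives, for the balls of $\tilde g$,
$$\frac1r\int_{B_r(0)}R_{\tilde g}\,\dvol_{\tilde g}=8\pi(\alpha-V)+\frac1r\int_{-r}^re_\alpha(a(z))\,dz+o(1).$$
For constant $a\in(0,1)$, the limit takes every value strictly between $8\pi(1-V)$ and $4\pi(\alpha+\alpha^{-1})-8\pi V$, by \eqref{ea}. The upper endpoint tends to $4\pi(V^{-1}-V)$ as $\alpha\downarrow V$, so we can achieve the value $L$. If instead $a$ alternates between two values on intervals of rapidly increasing length, the averages of $e_\alpha(a)$ oscillate and the limit does not exist.
\end{proof}

\end{document}
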